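\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\def\H{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\sd}{\mathsf{d}}

\title[Hidden boundaries in the Allen--Cahn limit]
{Hidden boundaries in the Allen--Cahn approximation of mean curvature flow:
failure of energy convergence for well-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

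\begin{document}

\begin{abstract}
General convergence theorems for the Allen--Cahn equation towards BV solutions of mean curvature flow assume that no energy is lost in the sharp-interface limit. We show that this assumption can fail for well-prepared initial data, in every dimension $d\geq3$, in every container and for every contact angle. The initial interface is smooth except at one conical point. A hidden sheet of any prescribed even multiplicity grows out of this point, and the limiting phase is not a BV solution. The proof rests on a parabolic gluing theorem, which realizes rotationally symmetric flows of weighted networks as limits of smooth embedded mean curvature flows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
The transition layers of the scalar Allen--Cahn equation converge to mean curvature flow (MCF) as their width tends to zero. Past singularities this holds in the sense of varifolds: the energy measures converge to a Brakke flow (Ilmanen~\cite{Ilm}) of integer multiplicity (Tonegawa~\cite{Ton}). The varifold may be larger than the boundary of the limiting phase, since layers that collapse onto each other leave a \emph{hidden boundary}.

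To obtain an equation for the phase alone, that is, a BV solution, one assumes that the energies converge to the perimeter of the limit. Luckhaus and Sturzenhecker~\cite{LS} introduced this hypothesis for the implicit time discretization. It underlies the convergence theorems of Laux and Otto~\cite{LO} for thresholding, of Laux and Simon~\cite{LSi} for the Allen--Cahn equation, and of Hensel and Laux~\cite{HL} for the Allen--Cahn equation with a contact angle. The last paper is our starting point.

If the hypothesis is violated initially, it can remain so, as Bronsard and Stoth~\cite{BS} showed. The question is whether the equation itself can destroy it. Several results suggest that it cannot. Energy convergence holds as long as a smooth flow exists~\cite{FLS,HM}, and when the entropy is below that of a double plane~\cite{Sun}. Its analogue holds for the time discretization of mean convex flows~\cite{DPL} and for almost every level set of the viscosity solution~\cite{ES,UL}. Bamler and Kleiner~\cite{BK} proved the multiplicity one conjecture for flows of smooth embedded surfaces in~$\R^3$. To our knowledge, no example was known in which well-prepared solutions of the scalar equation lose energy in the limit at a later time.

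Our first result provides such examples. The conclusion of the conditional theorems fails in them as well. Thus the hypothesis cannot be removed from \cite[Theorem~1]{HL}, and an unconditional theorem for all well-prepared data needs a weaker solution concept, such as those in \cite{Ilm,HL2}. For the Neumann problem~\cite{MT} the hidden sheet can also be placed on the wall of the container. Hence the non-concentration assumption~(A6) of Marshall-Stevens, Takada, Tonegawa and Workman~\cite{MTTW} is not propagated by the flow either.

The mechanism is the following. A double sheet is drawn out by a moving junction, at which four simple sheets balance its tension. This junction is the blow-down of a smooth embedded minimal surface, one of Karcher's saddle towers~\cite{Kar}. Our second result says that moving junctions can be replaced by small saddle towers so as to produce exact smooth flows, on a time interval independent of the size of the towers.

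Desingularization by such towers goes back to Traizet~\cite{Tra} and Kapouleas~\cite{Kap} for minimal surfaces, and it has been used for self-similar flows~\cite{Ngu}. Shao and Zou~\cite{SZ} and Hoffman, Mart\'in and White~\cite{HMW} showed that a single cone can emit self-expanders of arbitrarily large genus. Our flows are compact and not self-similar, so the gluing problem is parabolic. We combine a high-order expansion with a spectral estimate, as de~Mottoni and Schatzman~\cite{dMS} did for the Allen--Cahn equation. Since the towers are strongly unstable, the initial datum is then selected by a topological argument of Wa\.zewski type, as in Vel\'azquez~\cite{Vel}.

\subsection{Setting and assumptions}
Let $\Omega\subset\R^d$ be a smooth bounded domain with inner normal $\nu_{\p\Omega}$, and let $W(u)=\frac12(1-u^2)^2$. We consider
\begin{equation}\label{eq:AC}
\p_tu_\eps=\Delta u_\eps-\frac1{\eps^2}W'(u_\eps)\ \text{ in }\Omega,\qquad
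\nu_{\p\Omega}\cdot\nabla u_\eps=\frac1\eps\sigma'(u_\eps)\ \text{ on }\p\Omega,
\end{equation}
with initial data $u_{\eps,0}\in H^1(\Omega;[-1,1])$. Put $\psi(u)=\int_{-1}^u\sqrt{2W}$ and $c_0=\psi(1)$. We assume that $\sigma\in C^{1,1}(\R)$ is nondecreasing, that $\sigma'$ is supported in $[-1,1]$, and that $\sigma(-1)=0$ and $\sigma(1)=c_0\cos\alpha$ with $\alpha\in(0,\frac\pi2]$. This includes the class of~\cite{HL} and the Neumann case $\sigma\equiv0$. Obtuse angles are obtained by exchanging the phases. The energy measure and the energy are
\[
\mu^\eps_t=\Big(\frac\eps2|\nabla u_\eps|^2+\frac1\eps W(u_\eps)\Big)dx+\sigma(u_\eps)\,\H^{d-1}\llcorner\p\Omega,
\qquad E_\eps(u_\eps(t))=\mu^\eps_t(\overline\Omega).
\]
Problem~\eqref{eq:AC} has a unique solution. It lies in $L^2_tH^2_x\cap H^1_tL^2_x$ and satisfies $|u_\eps|\leq1$ and $\frac{d}{dt}E_\eps=-\int\eps(\p_tu_\eps)^2$, see \cite{HL,HM}.

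For $A\subset\Omega$ let $E(A)=c_0\H^{d-1}(\p^*A\cap\Omega)+c_0\cos\alpha\,\H^{d-1}(\p^*A\cap\p\Omega)$. The data are \emph{well-prepared} for $A(0)$ if $\psi(u_{\eps,0})\to c_0\chi_{A(0)}$ in $L^1$ and $E_\eps(u_{\eps,0})\to E(A(0))$. Along a subsequence one then has $\psi(u_\eps(t))\to c_0\chi_{A(t)}$. The theorem of Hensel and Laux states, for their class of $\sigma$, that if
\begin{equation}\label{eq:EC}
\lim_{\eps\downarrow0}\int_0^TE_\eps(u_\eps(t))\,dt=\int_0^TE(A(t))\,dt,
\end{equation}
then $A$ is a BV solution. In particular, $A$ has a normal velocity $V\in L^2(d\H^{d-1}dt)$, and
\begin{multline}\label{eq:BV}
\int_0^T\!\!\int_{\p^*A(t)\cap\Omega}\operatorname{div}_{\p^*A(t)}B\,d\H^{d-1}dt
+\cos\alpha\int_0^T\!\!\int_{\p^*A(t)\cap\p\Omega}\operatorname{div}_{\p\Omega}B\,d\H^{d-1}dt\\
=\int_0^T\!\!\int_{\p^*A(t)\cap\Omega}V\,\nu_{A(t)}\cdot B\,d\H^{d-1}dt
\end{multline}
for all test vector fields $B$ tangent to $\p\Omega$.

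Section~\ref{sec:results} contains the statements of both theorems. The gluing theorem is proved in Section~\ref{sec:gluing} and applied to the Allen--Cahn equation in Section~\ref{sec:hidden}.

\section{Main results}\label{sec:results}

\subsection{Failure of energy convergence}
We write $\sd_A$ for the signed distance to $\p A$, positive in $A$.

\begin{theorem}\label{thm:main}
\emph{i)} Let $d\geq3$, let $\Omega$ and $\sigma$ be as above, and let $m\geq2$ be even. There exist $T>0$, open sets $A(t)\Subset\Omega$ for $t\in[0,T]$, nonempty smooth compact hypersurfaces with boundary $\Gamma(t)\subset\Omega\setminus A(t)$ for $t\in(0,T]$, and smooth open sets $A_\eps$, such that the solutions of~\eqref{eq:AC} with $u_{\eps,0}=\tanh(\sd_{A_\eps}/\eps)$ have the following properties.
\begin{enumerate}[1.]
\item (Initial data) The data are well-prepared for $A(0)$. The boundary of $A(0)$ is smooth except at one point, near which $A(0)$ is a cone.
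\item (Hidden boundary) Put $\Gamma(0)=\emptyset$. As $\eps\downarrow0$, uniformly in $t\in[0,T]$,
\begin{gather*}
\psi(u_\eps(t))\to c_0\chi_{A(t)}\quad\text{in }L^1(\Omega),\\
\mu^\eps_t\overset{*}{\rightharpoonup}c_0\,\H^{d-1}\llcorner\p A(t)+m\,c_0\,\H^{d-1}\llcorner\Gamma(t).
\end{gather*}
Hence $\lim_{\eps\downarrow0}E_\eps(u_\eps(t))>E(A(t))$ for every $t\in(0,T]$, and~\eqref{eq:EC} fails along every subsequence.
\item (Failure of the motion law) There is no $V\in L^2(d\H^{d-1}dt)$ for which~\eqref{eq:BV} holds, on any time interval.
\end{enumerate}

\emph{ii)} Let $d=3$ and $\sigma\equiv0$, and suppose that $\p\Omega$ contains an open piece of a plane. Then properties 1--3 can also be achieved, for any integer $m\geq1$, with sets $A(t)\subset\Omega$ and discs $\Gamma(t)\subset\p\Omega$. The closure of $A(0)$ meets $\p\Omega$ only at its conical point.
\end{theorem}

An immediate loss of energy requires a singular point, see Lemma~\ref{lem:AC}. In this sense the singular set in i) is as small as possible. The theorem does not decide whether~\eqref{eq:EC} can fail for $d=2$, after the first singular time of a smooth interface, or for the particular data $\tanh(\sd_{A(0)}/\eps)$.

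\subsection{Desingularization of network flows}
Let $(r,\vartheta)$ be polar coordinates for $(x_1,x_2)$. Put $z=x_3$ if $d=3$, and $z=|(x_3,\dots,x_d)|$ if $d\geq4$. Let $\mathbb P$ be the region $\{r>0\}$ of the $(r,z)$-plane if $d=3$, and $\{r>0,\,z>0\}$ if $d\geq4$. A moving curve $\gamma(s,t)$ in $\mathbb P$ with unit normal $n$ generates a hypersurface $\widehat\gamma(t)\subset\R^d$. It moves by mean curvature if and only if
\begin{equation}\label{eq:curve}
\p_t\gamma\cdot n-\frac{\p_s^2\gamma\cdot n}{|\p_s\gamma|^2}+\frac{n\cdot e_r}{r}+(d-3)\frac{n\cdot e_z}{z}=0.
\end{equation}
At the axis $\{r=0\}$, smoothness of curves, functions and vector fields always means smoothness of the rotationally symmetric objects that they generate.

\begin{definition}\label{def:network}
A \emph{network flow} on $[0,T]$ consists of finitely many smooth junctions $P_v\colon[0,T]\to\mathbb P$, smooth regular edges $\gamma_e\colon[0,1]\times[0,T]\to\overline{\mathbb P}$ and multiplicities $m_e\in\mathbb N$, subject to the following conditions at all times.
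\begin{enumerate}[1.]
\item (Embeddedness) The junctions and edges form an embedded graph. Each edge starts at a junction and ends either at a junction or orthogonally on the axis. Apart from such an endpoint it lies in $\mathbb P$, and $z>0$ on it if $d\geq4$. The edges leave each junction in distinct directions.
\item (Motion law) Every edge solves~\eqref{eq:curve}.
\item (Balance) List the outgoing unit tangents at a junction counterclockwise, repeated according to multiplicity. The list $\tau_1,\dots,\tau_{2k}$ has even length and spans~$\R^2$, and with cyclic indices
\begin{equation}\label{eq:balance}
\sum_{j=1}^{2k}\tau_j=0,\qquad|\tau_{i+1}+\dots+\tau_{i+l}|>1\quad\text{for all $i$ and all odd $l\in[3,2k-3]$}.
\end{equation}
\end{enumerate}
Its \emph{measure} is $\mu_t=\sum_em_e\,\H^{d-1}\llcorner\widehat\gamma_e(t)$. Its \emph{phase} $A(t)$ consists of the points outside $\operatorname{supp}\mu_t$ that are separated from infinity by an odd total multiplicity.
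\end{definition}

For example, \eqref{eq:balance} holds for three edges of the same even multiplicity $m$ meeting at $120^\circ$. Indeed, the partial sums of the $\tau_j$ are then the lattice points on the boundary of an equilateral triangle of side $m$. Two of these points are at least $\sqrt3$ apart unless their indices differ cyclically by at most two.

\begin{theorem}\label{thm:gluing}
Given a network flow on $[0,T]$, there are, for all small $\lambda$ with $1/\lambda\in\mathbb N$, bounded open sets $A^\lambda(t)\subset\R^d$ whose boundaries form a smooth embedded MCF on $[0,T]$. These boundaries lie within distance $C\lambda$ of $\operatorname{supp}\mu_t$. As $\lambda\to0$, uniformly in $t$,
\[
\chi_{A^\lambda(t)}\to\chi_{A(t)}\ \text{ in }L^1,\qquad\H^{d-1}\llcorner\p A^\lambda(t)\overset{*}{\rightharpoonup}\mu_t.
\]
If $d=3$, the network flow is symmetric under $z\mapsto-z$, and all edges contained in $\{z=0\}$ have even multiplicity, then $A^\lambda(t)$ can be chosen symmetric.
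\end{theorem}

\section{Construction of the smooth flows}\label{sec:gluing}
We first set up the construction and state the intermediate results. They are proved in Section~\ref{sec:proofs} and combined in Section~\ref{sec:conclusion}. Constants $c,C>0$ do not depend on $\lambda$ or $t$. For a moving hypersurface with unit normal $\nu$, we denote by $V$, $H$ and $\II$ the velocity, the mean curvature and the second fundamental form in the direction $\nu$. Thus MCF reads $V=H$ in this section.

\subsection{Main steps and intermediate results}

\subsubsection{Saddle towers}
Let $\T=\R/2\pi\mathbb Z$, and let $\tau_1,\dots,\tau_{2k}$ be as in Definition~\ref{def:network}. Take real numbers $p_1<\dots<p_{2k}$, normalized by $(p_1,p_2,p_{2k})=(0,1,2)$. On $S=(\mathbb C\cup\{\infty\})\setminus\{p_1,\dots,p_{2k}\}$ consider the harmonic map
\begin{equation}\label{eq:tower}
(X,Y)(w)=\Big(-\sum_j\tau_j\log|w-p_j|,\ \sum_j(-1)^j\arg(w-p_j)\Big)\in\R^2\times\T.
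\end{equation}
We use the following classical result \cite{Kar,MRT,PT}.

\smallskip
\emph{There is exactly one choice of $(p_j)$ for which~\eqref{eq:tower} is conformal. It is then a proper minimal embedding, and its unit normal $N=(N',N_y)\in\R^2\times\R$ satisfies $N_y\neq0$ on the upper half-plane.}
\smallskip

To match this with the references, consider the convex polygon with consecutive sides~$\pi\tau_j$. By~\eqref{eq:balance}, non-adjacent vertices of opposite parity are more than $\pi$ apart. This gives the conditions of Jenkins and Serrin~\cite{JS} for a minimal graph with alternating boundary values $\pm\infty$, which is unique up to a vertical translation. Karcher's embedded tower is its conjugate, extended by reflection, and the singularities of its harmonic coordinates force the form~\eqref{eq:tower}. Conversely, the harmonic conjugate of $X$ maps the upper half-plane diffeomorphically onto the polygon, by the Rad\'o--Kneser--Choquet theorem for step functions~\cite{She}. So every conformal map~\eqref{eq:tower} comes from this graph.

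The words \emph{even} and \emph{odd} refer to the symmetry $w\mapsto\bar w$, which acts by $(X,Y)\mapsto(X,-Y)$. The \emph{$j$-th end} is a neighborhood of $p_j$ with coordinates $(\ell,y)=(X\cdot\tau_j,Y)\in[\ell_0,\infty)\times\T$. There
\[
X=\ell\tau_j+o_j+O(e^{-\ell})
\]
with all derivatives, for an \emph{offset} $o_j\perp\tau_j$. The complement of the ends is the \emph{core}, on which we put $\ell=\ell_0$.

\begin{lemma}\label{lem:tower}
\emph{(a)} Ends with the same direction have different offsets.

\emph{(b)} Every bounded even solution of $(\Delta_S+|\II_S|^2)\phi=0$ equals $a\cdot N'$ for some $a\in\R^2$.

\emph{(c)} The numbers $p_j$ depend smoothly on the directions $\tau_j$.
\end{lemma}

Statements of this kind are known \cite{CR,PT}. We include a proof because parallel ends are essential here. By (c), each junction carries a smooth family of towers. We parametrize it equivariantly by a fixed surface $S_v$ with fixed end coordinates $(\ell,y)$, and we write $L_v$ for its Jacobi operator.

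\subsubsection{The ansatz}
Replace each edge by $m_e$ copies, called \emph{sheets}. Put $\rho_v=P_v\cdot e_r$. Reparametrize the edges so that $|\p_s\gamma|=\rho_v$ wherever they end at $P_v$. Near such an endpoint, $s$ is measured from it. At each of its junctions, the $i$-th copy of an edge is assigned to the end of the tower that has the same direction and the $i$-th smallest offset. Here offsets are measured along one fixed normal field of the edge.

Since $\gamma$ solves~\eqref{eq:curve}, the linearization of~\eqref{eq:curve} in a direction $\Phi$ depends only on $\varphi=\Phi\cdot n$. It has the form
\[
\cL\varphi=\p_t\varphi-|\p_s\gamma|^{-2}\p_s^2\varphi+\text{lower order terms}.
\]
On each sheet choose a smooth normal field $h$ with $\cL(h\cdot n)=0$ and with $h=\rho_vo_j$ at the junctions, such that the fields on the copies of an edge are strictly ordered. To obtain them, extend the coefficients and data to $t\geq-\delta$, solve the Dirichlet problems with strictly ordered initial values, and apply the maximum principle.

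Cut the ends of all $S_v$ at $\ell=1/(2\lambda)$, and identify the two circles that belong to the same sheet, matching $y$. If a sheet ends on the axis, continue its end up to $\ell=1/\lambda$ instead, and collapse the last circle to a point. We obtain a closed surface $\Sigma_\lambda$, on which $s=\lambda\ell$. Fix a cutoff $\zeta(\ell)$ that vanishes for $\ell\leq\ell_0+1$ and equals $1$ for $\ell\geq\ell_0+2$. Fix a cutoff $\omega(s)$ that equals $1$ for $s\leq\frac14$ and vanishes for $s\geq\frac13$. Define $F^0=(U^0,Y)\colon\Sigma_\lambda\times[0,T]\to\overline{\mathbb P}\times\T$ by
\begin{equation}\label{eq:ansatz}
U^0=\zeta\,(\gamma+\lambda h)+(1-\zeta)P_v+\lambda\rho_v\,\omega\,\big(X-\zeta(\ell\tau_j+o_j)\big).
\end{equation}

For $1/\lambda\in\mathbb N$, a map $F=(U,\tilde Y)$ of this kind describes the closed hypersurface
\[
M^\lambda_t=\{(r,z)=U,\ \vartheta/\lambda=\tilde Y\bmod2\pi\}\subset\R^d.
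\]
It is invariant under the group $G$ generated by $\vartheta\mapsto\vartheta+2\pi\lambda$, by $\vartheta\mapsto-\vartheta$ and, if $d\geq4$, by $O(d-2)$. Invariant functions on $M^\lambda_t$ correspond to even functions on $\Sigma_\lambda$.

The hypersurface described by $F^0$ is embedded. Indeed, on $\{\ell\leq\ell_1\}$ we have $U^0=P_v+\lambda\rho_vX+O(\lambda^2)$. On $\{\ell\geq\ell_1/2\}$, each sheet is a graph over its edge of height $\lambda(h+O(e^{-\ell_1/2}))$, and different edges are at least $c\lambda\ell_1$ apart. So it suffices to take first $\ell_1$ large and then $\lambda$ small. The inner normal of this hypersurface fixes the signs of $N$ on all towers and of $n$ on all sheets. Along the $j$-th end, $N'$ then tends to the value $n_j$ of $n$ at the junction.

\subsubsection{Two linear problems}
A function on $S_v$, depending smoothly on parameters, is \emph{rapidly decaying} if it and all its derivatives, including those in the parameters, are $O(\ell^{-i})$ for every $i$.

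\begin{lemma}\label{lem:inner}
Let $f$ be even and rapidly decaying on $S_v\times[0,T]$. Let $q_j(t)$ be smooth with $2\pi\sum_jq_jn_j=\int_{S_v}fN'$. Then $L_v\phi=f$ has a smooth even solution such that, on the $j$-th end, $\phi-q_j\ell$ is the sum of a smooth function of $t$ and a rapidly decaying function.
\end{lemma}

\begin{lemma}\label{lem:outer}
Given smooth functions $f$ on the sheets and smooth $b_v\colon[0,T]\to\R^2$, there are smooth functions $\varphi$ on the sheets and smooth $a_v\colon[0,T]\to\R^2$ with
\begin{equation}\label{eq:outer}
\cL\varphi=f,\qquad\varphi_j=a_v\cdot n_j\ \text{ and }\ \sum_j\big(\p_s\varphi_j-a_v\cdot\p_sn_j\big)n_j=b_v\ \text{ at }P_v.
\end{equation}
If $f=0$, the field $\varphi n$ can be taken to be the same on all copies of an edge.
\end{lemma}

\subsubsection{Approximate flows of arbitrary order}
We treat $\lambda\in[0,\lambda_0]$ as a continuous parameter, and we allow $\lambda_0$ to shrink finitely many times. Consider the following classes of functions on $\Sigma_\lambda\times[0,T]$.
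\begin{itemize}
\item $\cO$ consists of the functions $\zeta f(s,t,\lambda)$, with $f$ smooth on each sheet up to $\lambda=0$.
\item $\cI$ consists of the functions that are rapidly decaying on each $S_v$, with parameters $(t,\lambda)$, and vanish for $\lambda\ell\geq\frac13$.
\item $\cF=\cO+\cI$ and $\cR=\cO+\lambda^{-1}\cI$.
\end{itemize}
Let $f^\out$ denote the limit of $f$ as $\lambda\to0$ at fixed $s\in(0,1)$, and $f^\inn$ its limit at a fixed point of $S_v$. Let $D$ denote differentiation in $(\ell,y)$ on the ends and in fixed charts on the cores. Taylor's formula gives the following rules.
\begin{enumerate}[(F1)]
\item $\cF$ is an algebra, closed under $\p_t$ and under composition with smooth functions. Moreover $\cF\cR\subset\cR$ and $D\cF\subset\lambda\cR$.
\item A function $f\in\cF$ lies in $\lambda\cF$ if and only if $f^\out=0$ and $f^\inn=0$.
\item A function $f\in\cR$ lies in $\lambda\cR$ if and only if its \emph{principal part} $(f^\out,(\lambda f)^\inn)$ vanishes. The second entry is always rapidly decaying.
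\end{enumerate}

A \emph{correction} is a pair $Z=(\Phi,\eta)$, where $\Phi\in\cF^2$ is even, $\Phi^\inn=a_v(t)$ is constant on each $S_v$, and $\eta\in\cI$ is odd. A \emph{configuration} is a map $F=F^0+\lambda Z$ with $Z$ a correction. Its \emph{residual} is $R(F)=V-H$.

\begin{proposition}\label{prop:approx}
For every $K\in\mathbb N$ there is a configuration with $R(F)\in\lambda^K\cR$ that is embedded for small $\lambda$.
\end{proposition}

\subsubsection{From approximate to exact flows}
The next result separates the fast instabilities of the towers from all other modes.

\begin{proposition}\label{prop:gap}
For every configuration there is $C$ such that, for small $\lambda$ and all $t$, the Jacobi operator $L^\lambda$ of $\lambda^{-1}M^\lambda_t$ has no eigenvalue in $[C\lambda^2,1/C]$ on $G$-invariant functions.
\end{proposition}

\begin{proposition}\label{prop:shadow}
For a sequence $\lambda\to0$, let $M_t$, $t\in[0,T/\lambda^2]$, be a smooth family of closed hypersurfaces in $\R^d$ of area at most $C\lambda^{1-d}$. Assume that $M_t$ and its normal are invariant under a compact group of isometries, and that
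\begin{enumerate}[1.]
\item $\II$, $\lambda^{-1}V$ and $\lambda^{-2d-4}(V-H)$ are bounded with all derivatives, uniformly in $\lambda$;
\item $L=\Delta+|\II|^2$ has no eigenvalue in $[C\lambda^2,1/C]$ on invariant functions.
\end{enumerate}
Then, for small $\lambda$, there is a smooth invariant function $\varphi$ with $\sup_t\|\varphi\|_{C^2(M_t)}=O(\lambda^{d+2})$ whose normal graph over $M_t$ is a MCF on $[0,T/\lambda^2]$.
\end{proposition}

\subsection{Proofs of the intermediate results}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:tower}]
(a) Two such ends are disjoint minimal graphs over the same half-cylinder. Their difference $g>0$ solves a uniformly elliptic equation $\operatorname{div}(\mathsf a\nabla g)=0$. If the offsets agreed, $g$ and $\nabla g$ would decay exponentially. Testing with $(\delta-g)_+$, where $0<\delta<\min_{\ell=\ell_0}g$, would then give $\nabla g=0$ on $\{g<\delta\}$. This is impossible.

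(b) The functions $\phi$ and $N$ extend smoothly across the punctures, and they solve $\Delta\phi+|\nabla N|^2\phi=0$ in any conformal metric on the sphere. On the closed upper hemisphere we can therefore write
\[
*(\phi\,dN-N\,d\phi)=d\Xi
\]
with a smooth $\R^3$-valued map $\Xi$. On the equator the normal derivatives of $\phi$ and $N'$ vanish. So the first two components of $\Xi$ are constant there, and we may take them to be zero. Since $N_y=0$ on the equator, $\Xi\cdot N$ vanishes there.

In conformal coordinates $\Delta\Xi=2(\p_2\phi\,\p_1N-\p_1\phi\,\p_2N)\perp N$ and $\nabla\Xi:\nabla N=0$. Hence $\Xi\cdot N$ solves the Jacobi equation. The solution $N_y$ has a sign, so it spans the Dirichlet kernel. After subtracting a constant from $\Xi$ we thus have $\Xi\cdot N\equiv0$, and differentiation gives $*d\phi=\Xi\cdot dN$. Therefore the gradient $\nabla^N\phi$, taken in the metric pulled back by $N$ and viewed as a tangent vector of $\mathbb S^2$, is bounded. By symmetry it is bounded on both hemispheres.

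Away from the finitely many branch points of $N$, the map $\phi N+\nabla^N\phi$ is harmonic, being the minimal surface with support function $\phi$ (see~\cite{MR}). As it is bounded, it equals a constant $a\in\R^3$. So $\phi=a\cdot N$, and evenness gives $a_3=0$.

(c) Write $\mathbf X=(X,Y)$. The double poles of $\p_w\mathbf X\cdot\p_w\mathbf X$ cancel because $|\tau_j|=1$, and this function is $O(w^{-4})$ at infinity. So it equals $Q(w)/\prod_j(w-p_j)$ for a real polynomial $Q$ of degree at most $2k-4$. Conformality means $Q=0$, which gives $2k-3$ equations for $2k-3$ unknowns. By the implicit function theorem and uniqueness, it suffices to show that $\dot Q=0$ implies $\dot p=0$ for variations with fixed $\tau_j$.

Such a variation is harmonic, and conformal to first order. Hence $\dot{\mathbf X}\cdot N$ is an even Jacobi field. It is bounded, because $\dot{\mathbf X}+\dot p_j\,\p_{\operatorname{Re}w}\mathbf X$ is bounded near $p_j$. By (b), $\dot{\mathbf X}-(a,0)=d\mathbf X(\mathsf v)$ for a vector field $\mathsf v$, which is holomorphic since $\dot Q=0$. As $|d\mathbf X|\sim|w-p_j|^{-1}$, it extends to the sphere with $\mathsf v(p_j)=-\dot p_j$. It vanishes at $p_1,p_2,p_{2k}$, hence identically.
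\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
Let $\phi_0=\zeta q_j\ell$ on the $j$-th end. Then $L_v\phi_0$ is rapidly decaying, and Green's formula gives $\int(L_v\phi_0)N'=2\pi\sum_jq_jn_j$. Subtracting $\phi_0$, we may assume $q_j=0$ and $\int fN'=0$.

Let $\mathcal X$ be the Hilbert space of even functions with $\int|D\phi|^2+\ell^{-4}\phi^2<\infty$. By Hardy's inequality its norm controls $\int\ell^{-2}\phi^2$. So $L_v\colon\mathcal X\to\mathcal X^*$ is a symmetric compact perturbation of an isomorphism.

Suppose that $\phi\in\mathcal X$ and that $L_v\phi$ is rapidly decaying. By interior estimates, $\phi$ and its derivatives grow at most polynomially. On each end the coefficients of $L_v-\p_\ell^2-\p_y^2$ decay exponentially, so $(\p_\ell^2+\p_y^2)\phi$ is rapidly decaying. Expanding in a Fourier series in $y$, we find that $\phi$ is affine in $\ell$ up to a rapidly decaying function. The slope is zero because $D\phi\in L^2$.

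In particular, by Lemma~\ref{lem:tower}(b), the kernel of $L_v$ is spanned by the two components of~$N'$. So the equation is solvable. The kernel has constant dimension, hence the solution orthogonal to it depends smoothly on $t$ in $\mathcal X$. The time derivatives of $L_v$ have rapidly decaying coefficients. The previous paragraph therefore applies inductively to all $\p_t^i\phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
The $n_j$ span $\R^2$, so $a_v$ is a linear function of the boundary values~$\varphi_j$. Near a junction, \eqref{eq:outer} is thus a parabolic system for $2k$ functions, with $2k-2$ boundary conditions of order zero and two of order one.

We check the complementing condition. Let $\operatorname{Re}\mu\geq0$ and $\mu\neq0$. A decaying solution of $\mu\varphi_j=\rho_v^{-2}\varphi_j''$ with $\varphi_j(0)=a\cdot n_j$ is $(a\cdot n_j)e^{-\rho_v\sqrt\mu s}$. The condition $\sum_j\varphi_j'(0)n_j=0$ gives $\sum_j(a\cdot n_j)^2=0$, so $a=0$. Points on the axis are interior points of the generated hypersurface. Hence Solonnikov's existence theorem and Schauder estimates~\cite{Sol} apply.

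Extend the coefficients and data to $t\geq-\delta$, with data vanishing near $t=-\delta$, and solve with zero initial values. All compatibility conditions hold, so the solution is smooth. If $f=0$, the fields $\varphi n$ on the copies of an edge solve the same Dirichlet problem, and therefore agree.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
We drop the index $v$ from $\rho_v$ and $a_v$. Where $s\geq\frac13$, a configuration is a hypersurface of revolution, and its residual is the left-hand side of~\eqref{eq:curve}. The formulas below are only needed for $s\leq\frac12$, hence away from the axis.

\emph{Step 1: Structure of the residual.}
Let $F=(U,\tilde Y)$ be a configuration, and put $r=U\cdot e_r$. Since $U^\inn=P_v$ is constant, (F2) gives
\[
\mathsf p:=(\lambda^{-1}DU,D\tilde Y)\in\cF,\qquad\mathsf p^\inn=(\rho DX,DY),\qquad\mathsf p^\out=(\p_s\gamma\,d\ell,dy).
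\]
For small $\lambda$, therefore, $\mathsf p$ stays in a compact set of matrices of rank two. In the orthonormal frame $(e_r,e_z,e_\vartheta)$, the coordinate tangent vectors of $\lambda^{-1}M^\lambda_t$ are $(\lambda^{-1}DU,rD\tilde Y)$. So $\nu$ is a smooth function of $(r,\mathsf p)$, and
\begin{equation}\label{eq:VH}
V=\nu\cdot(\p_tU,\lambda r\,\p_t\tilde Y),\qquad H=\lambda^{-1}\mathsf A(r,\mathsf p)[D\mathsf p]+\mathsf B(U,\mathsf p).
\end{equation}
Here $\mathsf A$ and $\mathsf B$ are smooth, and $\mathsf A$ is linear in $D\mathsf p$. The term $\mathsf B$ collects the derivatives of $r$ and of the frame, and the curvature of the spheres $\mathbb S^{d-3}$. For constant $r$ and $\mathsf p=D(X_*,Y_*)$, the quantity $\mathsf A(r,\mathsf p)[D\mathsf p]$ is the mean curvature of the surface $(X_*,rY_*)$ in Euclidean $\R^3$.

By (F1) we have $V\in\cF$ and $R(F)\in\cR$. The principal part of $R(F)$ vanishes, because $\gamma$ solves~\eqref{eq:curve} and the towers are minimal. Thus $R(F)\in\lambda\cR$ for every configuration. The same computation shows that the second fundamental form of $\lambda^{-1}M^\lambda_t$ has components in $\lambda\cR\subset\cF$.

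\emph{Step 2: Linearization.}
Let $Z=(\Phi,\eta)$ be a correction. At fixed points of $S_v$, write $\Phi=a+\lambda\Phi_1+O(\lambda^2)$, and put $a_r=a\cdot e_r$. The variation of $\mathsf p$ in the direction $Z$ is $(\lambda^{-1}D\Phi,D\eta)$. It lies in $\cF$ and has inner limit $(D\Phi_1,D\eta^\inn)$. By~\eqref{eq:VH}, $dR_F(Z)\in\cR$. We claim that its principal part is
\begin{equation}\label{eq:principal}
\big(\cL(\Phi^\out\cdot n),\ -\rho^{-2}L_v\phi\big),\qquad\text{where }\phi=(\Phi_1-a_rX)\cdot N'+\rho\,\eta^\inn N_y.
\end{equation}
The first entry is the definition of $\cL$. Only $\mathsf A$ contributes to the second. It gives minus the derivative at $\theta=0$ of the Euclidean mean curvature of
\[
\big(\rho X+\theta\Phi_1,\ (\rho+\theta a_r)(Y+\theta\eta^\inn)\big).
\]
We may subtract the dilation $a_r(X,Y)$ from the variation field, since dilations preserve minimality. What remains has normal component $\phi$. This proves the claim.

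The expression~\eqref{eq:principal} does not depend on $F$. Integrating $dR$ along a segment, we conclude that for $i\geq1$ the function $\lambda^{-i}(R(F+\lambda^iZ)-R(F))$ lies in $\cR$ and has principal part~\eqref{eq:principal}.

\emph{Step 3: Every even principal part $(f,f_v)$ is attained.}
Solve~\eqref{eq:outer} with $b_v=-\frac{\rho^2}{2\pi}\int f_vN'$. On each sheet choose a smooth field $\Phi^o$ with normal component $\varphi$ and with value $a$ at each junction. We take the same tangential component on all copies of an edge. The numbers
\[
q_j=\p_s\Phi^o(0)\cdot n_j=\p_s\varphi_j-a\cdot\p_sn_j
\]
satisfy the hypothesis of Lemma~\ref{lem:inner} for the right-hand side $-\rho^2f_v$. Let $\phi$ be the resulting solution, and put
\[
\phi'=\phi-\big(\zeta\ell\,\p_s\Phi^o(0)-a_rX\big)\cdot N'.
\]
On each end the terms linear in $\ell$ cancel. So $\phi'$ is a function of $t$ plus a rapidly decaying function. Since $N'-n_j$ and $N_y$ decay exponentially,
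\begin{equation}\label{eq:Z}
\Phi=\zeta\Phi^o+(1-\zeta)a+\lambda\omega\phi'N',\qquad\eta=\rho^{-1}\omega\phi'N_y
\end{equation}
is a correction. It has $\Phi_1=\zeta\ell\,\p_s\Phi^o(0)+\phi'N'$, so~\eqref{eq:principal} equals $(f,f_v)$.

\emph{Step 4: Iteration.}
Suppose $R(F)\in\lambda^i\cR$ with $i\geq1$. Apply Step~3 to the principal part of $-\lambda^{-i}R(F)$, and call the result $Z_i$. By Step~2 and (F3), $R(F+\lambda^iZ_i)\in\lambda^{i+1}\cR$. Starting from $F^0$, we reach any order $K$.

It remains to check embeddedness. In the first step, $(\lambda^{-1}R(F^0))^\out=\cL(h\cdot n)=0$. By Lemma~\ref{lem:outer}, the field $\Phi^o$ in $Z_1$ is then the same on all copies of an edge. So, by~\eqref{eq:Z}, the total correction translates each core and displaces all copies of an edge together, up to an error that is $O(\lambda)$ in $C^1$ after magnification by $\lambda^{-1}$. The argument given for $F^0$ therefore applies to $F$.
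\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
By Step~1 above, $L^\lambda$ has coefficients in $\cF$ and converges to $\rho_v^{-2}L_v$ on $S_v$. On the sheets it differs from the Jacobi operator of a hypersurface of revolution by terms in $\cI$. Thus, for $\ell_0+2\leq\ell\leq1/(2\lambda)$,
\begin{equation}\label{eq:Lsheet}
L^\lambda=\mathsf a\,\p_\ell^2+\mathsf a'\p_y^2+\lambda\mathsf b\,\p_\ell+\lambda^2\mathsf c+(\text{terms of order $\leq2$ with coefficients in }\cI).
\end{equation}
Here $\mathsf a,\mathsf a'>0$ and $\mathsf b,\mathsf c$ are smooth functions of $(s,t,\lambda)$, and $\mathsf a=\rho_v^{-2}$ at $s=\lambda=0$.

Suppose the assertion fails. Then along a sequence $\lambda\to0$, with converging times, there are even functions $\varphi\neq0$ and numbers $\kappa>0$ such that
\[
L^\lambda\varphi=\kappa^2\varphi,\qquad\kappa\to0,\qquad\lambda/\kappa\to0.
\]

\emph{Step 1: A barrier.}
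On each sheet fix a smooth function $\hat s$ that equals $s$ for $s\leq\frac14$, is positive away from the junctions, and is constant near the axis. Put $\hat\ell=\hat s/\lambda$ and $\Theta=(1-1/\hat\ell)e^{-\delta\kappa\hat\ell}$. For $\ell_1\leq\ell\leq1/(4\lambda)$, formula~\eqref{eq:Lsheet} and the inequality $\lambda\ell^{-2}\leq\lambda^2+\ell^{-4}$ give
\[
e^{\delta\kappa\hat\ell}(L^\lambda-\kappa^2)\Theta\leq-c\ell^{-3}+C\ell^{-4}+C(\delta^2\kappa^2+\lambda\kappa+\lambda^2)-\tfrac12\kappa^2.
\]
On the rest of the sheet the same bound holds without the first two terms. Fix $\delta$ small and $\ell_1$ large. Then $\Theta$ is eventually a positive strict supersolution on $\{\ell\geq\ell_1\}$. Normalize $\sup_{\ell\leq\ell_1}|\varphi|=1$. The maximum principle for $\varphi/\Theta$ yields
\begin{equation}\label{eq:decay}
|\varphi|\leq Ce^{-\delta\kappa\hat\ell}.
\end{equation}
By elliptic estimates, $\varphi$ is bounded in $C^3$. Along a subsequence it converges on each $S_v$ to a bounded even Jacobi field, and one of these limits is nonzero. Fix that junction. By Lemma~\ref{lem:tower}(b), the limit is $a\cdot N'$ with $a\neq0$.

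\emph{Step 2: The scale $1/\kappa$.}
Let $\bar\varphi(\ell)$ be the $y$-average of $\varphi$ on the $j$-th end. Put $\mathsf m=\exp\int_0^s\mathsf b/\mathsf a$. Averaging~\eqref{eq:Lsheet} gives
\begin{equation}\label{eq:average}
\p_\ell(\mathsf m\,\p_\ell\bar\varphi)=\kappa^2\,\mathsf m\,\bar\varphi/\mathsf a+O(\lambda^2+\ell^{-3}).
\end{equation}
Since $\bar\varphi$ is bounded, each interval $[\ell,\ell+1/\kappa]$ contains a point where $|\p_\ell\bar\varphi|\leq C\kappa$. Integrating~\eqref{eq:average} from this point gives $|\p_\ell\bar\varphi|\leq C(\kappa+\ell^{-2})$ for $\ell\leq1/(3\lambda)$.

By~\eqref{eq:average}, any limit of the functions $x\mapsto\bar\varphi(x/\kappa)$ on $(0,\infty)$ is a bounded solution of $g''=\rho_v^2g$. The gradient bound shows that $g(0+)=\lim_{\ell\to\infty}a\cdot N'=a\cdot n_j$. Hence
\begin{equation}\label{eq:neck}
\bar\varphi(x/\kappa)\to(a\cdot n_j)\,e^{-\rho_vx}.
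\end{equation}

\emph{Step 3: Testing with a translation.}
Let $J=\omega\,a\cdot\nu'$ near the chosen junction and $J=0$ elsewhere, where $\nu'$ is the $(r,z)$-part of $\nu$. Then $J\in\cF$, so $L^\lambda J\in\lambda^2\cO+\cI$ by~\eqref{eq:Lsheet}. Its inner limit is $\rho_v^{-2}L_v(a\cdot N')=0$. Hence $|L^\lambda J|\leq C(\lambda^2+\lambda\ell^{-2})$.

The operator $L^\lambda$ is symmetric with respect to the measure that the area induces on $\Sigma_\lambda$. After normalization, its density on $\operatorname{supp}J$ belongs to $\cF$ and is bounded below by a positive constant. With~\eqref{eq:decay} we get
\[
\kappa\int\varphi J=\frac1\kappa\int\varphi\,L^\lambda J=O\Big(\frac{\lambda^2}{\kappa^2}+\frac\lambda\kappa\Big)\to0.
\]
On the other hand, $J$ and the density are independent of $y$ up to terms in $\cI$. By~\eqref{eq:decay}, \eqref{eq:neck} and dominated convergence, the left-hand side tends to a positive multiple of $\sum_j(a\cdot n_j)^2>0$. This is a contradiction.
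\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shadow}]
Parametrize $M_t$ along normal trajectories. The normal graph of $\varphi$ moves by mean curvature if and only if
\begin{equation}\label{eq:graph}
\p_t\varphi=L\varphi+f,\qquad f=H-V+\mathcal Q(\varphi),
\end{equation}
where the remainder is quasilinear and satisfies $|\mathcal Q(\varphi)|\leq C\|\varphi\|_{C^2}^2$ for small $\varphi$. We work with invariant functions and write $\|\cdot\|$ for the norm of $L^2(M_t)$. Since $\II$ is bounded with all derivatives, local elliptic and parabolic estimates hold with uniform constants.

\emph{Step 1: The unstable space.}
Let $\Pi(t)$ be the spectral projection of $L$ onto the eigenvalues above the gap. These lie in a fixed compact subset of $(0,\infty)$. So $\Pi=\frac1{2\pi i}\oint(\mu-L)^{-1}d\mu$ along a fixed contour, on which the resolvent is bounded from $L^2$ to $H^2$.

The time derivative of the metric is $-2V\II$, and that of $\II$ is linear in $V$ and $\nabla^2V$. Hence $\|\p_tL\|_{H^2\to L^2}\leq C\lambda$, and therefore $\|\p_t\Pi\|\leq C\lambda$. Differentiating $\Pi^2=\Pi$ gives $(1-\Pi)(\p_t\Pi)(1-\Pi)=0$. The area element changes at the rate $-VH=O(\lambda^2)$. For $e_+=\|\Pi\varphi\|$ and $e_-=\|(1-\Pi)\varphi\|$, equation~\eqref{eq:graph} thus gives, wherever the respective quantity is positive,
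\begin{equation}\label{eq:cone}
\dot e_+\geq ce_+-C\lambda(e_++e_-)-\|f\|,\qquad\dot e_-\leq C\lambda^2e_-+C\lambda e_++\|f\|.
\end{equation}

\emph{Step 2: A trapping region.}
Let $\beta(t)=\lambda^{d+2}e^{\Lambda_2\lambda^2t}$, and consider the region
\begin{equation}\label{eq:box}
e_+\leq\Lambda_1\lambda\beta,\qquad e_-\leq\beta.
\end{equation}
We choose first $\Lambda_1$ large, then $\Lambda_2$ large, and finally $\lambda$ small. Take $\varphi(0)$ in the closed ball $\mathcal B$ of radius $\Lambda_1\lambda\beta(0)$ in the finite-dimensional range of $\Pi(0)$. As $L$ is bounded on this range, $\|\varphi(0)\|_{C^3}\leq C\|\varphi(0)\|$.

While the parabolic $C^{2,1/2}$ norm of $\varphi$ stays below a small fixed constant, \eqref{eq:graph} can be read as a linear uniformly parabolic equation with bounded H\"older coefficients and right-hand side $H-V$. If also~\eqref{eq:box} holds, local Schauder estimates improve the bound on this norm to $C\beta$. So the solution exists and is $O(\beta)$ in $C^2$ for as long as it satisfies~\eqref{eq:box}. During this time
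\[
\|f\|\leq C\lambda^{(1-d)/2}(\lambda^{2d+4}+\beta^2)\leq\lambda^2\beta.
\]
On the two faces of the region~\eqref{eq:box}, the inequalities~\eqref{eq:cone} now give
\begin{align*}
e_-=\beta\quad&\Longrightarrow\quad\dot e_-\leq C(1+\Lambda_1)\lambda^2\beta<\dot\beta,\\
e_+=\Lambda_1\lambda\beta\quad&\Longrightarrow\quad\dot e_+\geq(c\Lambda_1-C)\lambda\beta>\Lambda_1\lambda\dot\beta.
\end{align*}
Thus a solution can leave only through the face $e_+=\Lambda_1\lambda\beta$, and it meets this face transversally.

\emph{Step 3: Choice of the initial datum.}
If $\Pi=0$, we are done. Otherwise, suppose that every solution starting in $\mathcal B$ reaches this face by time $T/\lambda^2$. By transversality, the first hitting time depends continuously on $\varphi(0)$, and it is zero on $\p\mathcal B$. Identify the ranges of $\Pi(t)$ by a continuous family of isometries. The hitting point, multiplied by $\beta(0)/\beta(t)$, then defines a retraction of $\mathcal B$ onto $\p\mathcal B$. This contradicts Brouwer's theorem. Hence some solution satisfies~\eqref{eq:box} on the whole interval.
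\end{proof}

\subsection{Proof of Theorem~\ref{thm:gluing}}\label{sec:conclusion}
Apply Proposition~\ref{prop:approx} with $K=2d+4$. By Step~1 of its proof and by Proposition~\ref{prop:gap}, the family $\lambda^{-1}M^\lambda_{\lambda^2t}$ satisfies the hypotheses of Proposition~\ref{prop:shadow}. The resulting exact flow is embedded, since it differs from this family by $O(\lambda^{d+2})$ in $C^2$. Scale it back, and let $A^\lambda(t)$ be the enclosed region.

The flow lies within $C\lambda$ of $\operatorname{supp}\mu_t$. Its part in $\{s\leq\delta\}$ has area $O(\delta+\lambda)$. The rest consists of $m_e$ graphs over each $\widehat\gamma_e(t)$, which tend to zero in $C^1$. This gives the convergence of the measures. Counting crossings gives the convergence of the phases.

In the symmetric case, use mirror images of the towers at junctions that are mirror images of each other. At a junction on $\{z=0\}$, the reflection $\mathsf R$ satisfies $\mathsf R\tau_j=\tau_{j_0-j}$, where $j_0$ is odd by the assumption on the multiplicities. The punctures $-p_{j_0-j}$ make~\eqref{eq:tower} conformal too. By uniqueness, the upper half-plane has an anticonformal involution that sends $p_j$ to $p_{j_0-j}$. By~\eqref{eq:tower} it transforms $X$ into $\mathsf RX+\text{const}$, and it preserves $Y\in(0,\pi)$ because $j_0$ is odd. So the tower is symmetric after a translation. The conditions on $h$ and on the corrections are preserved under averaging with the mirror image. Finally, add the reflection to the group in Proposition~\ref{prop:shadow}. \qed

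\section{Creation of a hidden boundary}\label{sec:hidden}
We construct a network flow whose multiple edge grows out of a point. We then approximate smooth flows by solutions of~\eqref{eq:AC}, and we conclude with a diagonal argument.

\subsection{A network flow coming out of a cone}

\begin{proposition}\label{prop:cone}
Let $d\geq3$ and let $m\geq2$ be even. There is a bounded family of networks for $t\in(0,T_0]$ that is a network flow on every compact subinterval. It has one junction, $m$ loops of multiplicity one, and one edge of multiplicity $m$ that ends on the axis. Its phase is generated by the regions inside the loops. As $t\downarrow0$,
\[
\chi_{A(t)}\to\chi_{A(0)}\ \text{ in }L^1,\qquad\mu_t\overset{*}{\rightharpoonup}\mu_0:=\H^{d-1}\llcorner\p A(0),
\]
where $A(0)$ is a cone near the origin and $\p A(0)\setminus\{0\}$ is smooth. If $d=3$, the networks can be chosen symmetric under $z\mapsto-z$, with the multiple edge contained in $\{z=0\}$ and the loops meeting this line only at the junction.
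\end{proposition}

\begin{proof}
\emph{Step 1: A self-similar network.}
The graph $z=\sqrt t\,f(r/\sqrt t)$ solves~\eqref{eq:curve} if and only if
\begin{equation}\label{eq:ODE}
\frac{f''}{1+f'^2}=\frac{f-rf'}2-\frac{f'}r+\frac{d-3}f.
\end{equation}
Put $z_0=\sqrt{2d+8}$. On a small disc of radius $r_0$, the implicit function theorem gives a smooth radial solution $f_0$ with $f_0(r_0)=z_0$ and $f_0'=O(r_0)$. Its graph will be the multiple edge. Let $e$ be its unit tangent at $r_0$, pointing towards increasing $r$.

Choose distinct angles $\theta_1,\dots,\theta_m$ close to $\frac\pi3$ with $\sum_i\cos\theta_i=\frac m2$. Rotating $e$ by the angles $\pm\theta_i$ gives $2m$ unit vectors with sum $me$. Together with $m$ copies of $-e$ they satisfy~\eqref{eq:balance}, by continuity from the example after Definition~\ref{def:network}. For small $r_0$ they point towards increasing $r$ and have slopes in $[-2,2]$. Let $f_1,\dots,f_{2m}$ be the solutions of~\eqref{eq:ODE} that leave $(r_0,z_0)$ with these slopes, in increasing order.

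Let $f$ be one of them. While $f'<0$ and $f>0$ we have $f''\geq f/2$, so $f'^2-f^2/2$ decreases. At a zero of $f'$ we have $f''>0$, so $f'$ stays positive afterwards. Hence $f^2\geq2d$ and $f'\geq-2$ throughout. The function $g=rf'-f$ satisfies
\begin{equation}\label{eq:g}
g'=(1+f'^2)\Big(-\frac r2\,g-f'+\frac{(d-3)r}{f}\Big),\qquad(f/r)'=g/r^2.
\end{equation}
The first equation gives $g\leq C$, and the second then shows that $(f+C)/r$ is nonincreasing. So $f'=(g+f)/r$ is bounded, $f$ exists on $[r_0,\infty)$, and $f/r$ has a limit $\mathsf k$. Comparison with $-C/r$ in~\eqref{eq:g} gives $g\geq-C/r$, whence $f\leq\mathsf kr+C/r$. This forces $\mathsf k>0$. Then $r/f$ is bounded, and~\eqref{eq:g} also gives $g\leq C/r$. Altogether,
\begin{equation}\label{eq:asymptotics}
f_j=\mathsf k_jr+O(1/r),\qquad f_j'\to\mathsf k_j>0.
\end{equation}

Let $i<j$. At a first zero of $f_j'-f_i'$ we would have
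\[
f_j''-f_i''=(1+f_i'^2)(f_j-f_i)\Big(\frac12-\frac{d-3}{f_if_j}\Big)>0,
\]
which is impossible. So $f_j-f_i$ is strictly increasing, and $\mathsf k_i<\mathsf k_j$ by~\eqref{eq:asymptotics}.

For the symmetric version in $d=3$, take $z_0=0$ and $f_0\equiv0$ instead. The term $(d-3)/f$ is then absent. The solutions with positive initial slope are increasing, and the argument from~\eqref{eq:g} onwards applies to them. The others are their reflections.

\emph{Step 2: Closing the ends.}
On $\{r>0\}$, the flows $\sqrt t\,f_j(r/\sqrt t)$ attain the smooth initial values $\mathsf k_jr$ locally in $C^1$. By local parabolic regularity they are smooth there up to $t=0$. Cut the $2m$ rays at $r=3$, and join consecutive pairs smoothly by disjoint arcs in $\mathbb P\cap\{r\geq3\}$. We obtain $m$ loops based at the origin with disjoint interiors. Let $A(0)$ be generated by these interiors.

Away from the origin, \eqref{eq:curve} determines a formal power series in $t$ for the evolution of the loops. By Borel's lemma this is the Taylor series of a smooth family of curves. In $\{1\leq r\leq2\}$, interpolate between this family and the flows $\sqrt t\,f_j(r/\sqrt t)$, which have the same Taylor series. For small $t>0$ we obtain embedded networks $\gamma^0$ that are exactly self-similar in $\{r\leq1\}$. Their error in~\eqref{eq:curve} is supported in $\{r\geq1\}$ and vanishes to infinite order at $t=0$.

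\emph{Step 3: Removing the error.}
As in~\cite{DGK}, we perturb $\gamma^0$ by a normal field $\varphi n$ with $\varphi_j=a\cdot n_j$ at the junction. We add the tangential field of size $a\cdot\tau_j$, cut off at distance $c\sqrt t$ from the junction, so that the edges stay attached. The motion law and the balance of the tangents then take the form~\eqref{eq:outer}, with $s$ denoting arclength and with the multiple edge counted $m$ times. The data $(f,b)$ consist of the error from Step~2 and of smooth terms that are at least quadratic in $\varphi,\p_s\varphi,\p_s^2\varphi,\p_t\varphi,a,\dot a$. Those in $b$ involve only $\varphi$, $\p_s\varphi$ and $a$.

Put $t_i=2^{-i}T_0$, and rescale the time interval $[t_{i+1},t_i]$ parabolically to $[\frac12,1]$. The rescaled networks have uniformly bounded geometry, and near the junction and the multiple edge they do not depend on $i$. Let $[\varphi]_i$ be the parabolic $C^{2,1/2}$ norm of the rescaled perturbation. Let $[f,b]_i$ be the corresponding $C^{0,1/2}\times C^{1,1/2}$ norm of the data. The complementing condition was checked in Lemma~\ref{lem:outer}. So the Schauder estimate for the linear problem reads
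\[
[\varphi]_i\leq C_1\big([\varphi]_{i+1}+[f,b]_i\big),
\]
with $C_1$ independent of $i$ and of small $T_0$. Fix $K\geq1$ with $2^K\geq2C_1$. For data and solutions that vanish near $t=0$, it follows that
\[
\sup_it_i^{-K}[\varphi]_i\leq2C_1\sup_it_i^{-K}[f,b]_i.
\]
Cutting off general data near $t=0$ and passing to the limit, we obtain a bounded solution operator between these weighted spaces.

The error from Step~2 has weighted norm $O(T_0)$, and the other terms are quadratic. For small $T_0$, the contraction principle gives a solution with $[\varphi]_i\leq CT_0t_i^K$. It is symmetric if $\gamma^0$ is. It is smooth for $t>0$, by difference quotients in $t$ and the equation. The perturbation is small in the scale-invariant $C^2$ norm, so embeddedness and~\eqref{eq:balance} persist.

Finally, the networks converge in $C^1$ to the initial loops away from the origin. Moreover $\mu_t(B_\delta)\leq C\delta^{d-1}$ for $t\leq\delta^2$. This gives the stated limits as $t\downarrow0$.
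\end{proof}

\subsection{Approximation of smooth flows}
The following lemma is the relative energy argument of Fischer, Laux and Simon~\cite{FLS}. We give the proof because of the boundary condition.

\begin{lemma}\label{lem:AC}
Let $\mathscr A(t)\subset\R^d$, $t\in[0,T]$, be bounded open sets whose boundaries form a smooth embedded MCF. Assume one of the following.
\begin{enumerate}[(a)]
\item $\mathscr A(t)\Subset\Omega$ for all $t$.
\item $\sigma\equiv0$, and the sets $\mathscr A(t)$ are symmetric under $x_d\mapsto-x_d$ and compactly contained in a ball centered at the origin in which $\Omega$ coincides with $\{x_d>0\}$.
\end{enumerate}
If the data are well-prepared for $\mathscr A(0)\cap\Omega$, then, uniformly in $t$,
\[
\psi(u_\eps(t))\to c_0\chi_{\mathscr A(t)}\ \text{ in }L^1(\Omega),\qquad\mu^\eps_t\overset{*}{\rightharpoonup}c_0\,\H^{d-1}\llcorner(\p\mathscr A(t)\cap\Omega).
\]
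\end{lemma}

\begin{proof}
Write $u=u_\eps$ and $\sd=\sd_{\mathscr A(t)}$. Let $\eta$ be an even cutoff with small support, $\eta(0)=1$ and $0\leq\eta(x)\leq1-c\min\{x^2,1\}$. Let $\tilde\eta$ be an even cutoff with small support that equals $1$ near $\operatorname{supp}\eta$. Put $\xi=\eta(\sd)\nabla\sd$ and $B=-\tilde\eta(\sd)\,\p_t\sd\,\nabla\sd$. Then
\[
\p_t\xi+(B\cdot\nabla)\xi+(\nabla B)^{\mathsf T}\xi=0,\qquad(\xi\cdot\nabla)B=0,\qquad|B\cdot\xi+\nabla\cdot\xi|^2\leq C(1-|\xi|^2).
\]
Both fields vanish near $\p\Omega$ in case (a), and they are tangent to it in case (b). So the integrations by parts below produce no boundary terms.

Let $e_\eps$ be the bulk energy density, and put $w=\sqrt\eps\,\nabla u-\sqrt{2W/\eps}\,\xi$. The relative energy is
\[
\mathscr E=E_\eps(u)-\int_\Omega\xi\cdot\nabla\psi(u)=\int_\Omega\Big(\frac12|w|^2+\frac W\eps(1-|\xi|^2)\Big)+\int_{\p\Omega}\sigma(u).
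\]
We use the identities
\begin{align*}
\int\eps\,\p_tu\,B\cdot\nabla u&=\int e_\eps\nabla\cdot B-\eps\nabla u\cdot(\nabla u\cdot\nabla)B,\\
\int\nabla\psi(u)\cdot(B\cdot\nabla)\xi&=\int\nabla\psi(u)\cdot\big(B\,\nabla\cdot\xi-\xi\,\nabla\cdot B\big).
\end{align*}
The first follows from~\eqref{eq:AC}. The second holds because $\nabla\cdot(\xi\otimes B-B\otimes\xi)$ is divergence-free and tangential. Together with the energy identity they give
\begin{align*}
\frac{d\mathscr E}{dt}={}&-\int\sqrt\eps\,(\p_tu+B\cdot\nabla u)\Big(\sqrt\eps\,\p_tu-\sqrt{2W/\eps}\;\nabla\cdot\xi\Big)\\
&+\int\big(e_\eps-\xi\cdot\nabla\psi(u)\big)\nabla\cdot B-\int w\cdot(w\cdot\nabla)B.
\end{align*}
The two factors in the first integral differ by $B\cdot w+\sqrt{2W/\eps}\,(B\cdot\xi+\nabla\cdot\xi)$. Using $-xy\leq\frac14(x-y)^2$ and $\sigma\geq0$, we obtain $\frac{d}{dt}\mathscr E\leq C\mathscr E$. Well-preparedness gives $\mathscr E(0)\to0$, so $\mathscr E\to0$ uniformly in $t$. In other words, $\mu^\eps_t-\xi\cdot\nabla\psi(u)\,dx\to0$ in total variation.

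By the energy identity, $\psi(u)$ is bounded in $L^\infty_tBV_x\cap C^{1/2}_tL^1_x$. Let $c_0\chi$ be a limit point in $C_tL^1_x$. Then $\chi$ takes values in $\{0,1\}$. Since $|\xi|<1$ off $\p\mathscr A(t)$, the function $\chi(t)$ is locally constant there. By continuity in time, $\chi(t)=\chi_{\mathscr A(t)}$. Hence $\xi\cdot\nabla\psi(u)\,dx$, tested against functions in $C^1(\overline\Omega)$, converges to $c_0\,\xi\cdot\nabla\chi=c_0\H^{d-1}\llcorner(\p\mathscr A(t)\cap\Omega)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
i) Rescale and translate the flow of Proposition~\ref{prop:cone} so that it lies in a ball compactly contained in $\Omega$. Put $T=T_0/2$, and let $\Gamma(t)$ be the hypersurface generated by the multiple edge. Then
\[
\mu_t=\H^{d-1}\llcorner\p A(t)+m\,\H^{d-1}\llcorner\Gamma(t).
\]
We measure distances between functions in $L^1$, and between measures in the bounded Lipschitz metric. The map $t\mapsto(\chi_{A(t)},\mu_t)$ is uniformly continuous on $[0,2T]$.

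For large $i$, apply Theorem~\ref{thm:gluing} on $[1/i,T+1/i]$. This gives a smooth flow $\mathscr A_i(t)\Subset\Omega$, $t\in[0,T]$, whose phase and area measure are within $1/i$ of $(\chi_{A(t+1/i)},\mu_{t+1/i})$. By the coarea formula, the data $\tanh(\sd_{\mathscr A_i(0)}/\eps)$ are well-prepared for $\mathscr A_i(0)$. Lemma~\ref{lem:AC} provides a strictly decreasing sequence $\eps_i\to0$ with the following property. For $\eps\leq\eps_i$ and all $t$, the pair $c_0^{-1}(\psi(u_\eps(t)),\mu^\eps_t)$ arising from these data is within $1/i$ of the phase and area measure of $\mathscr A_i(t)$.

Put $A_\eps=\mathscr A_i(0)$ for $\eps_{i+1}<\eps\leq\eps_i$. Then property~2 holds. At $t=0$ it says that the data are well-prepared, which gives property~1.

For property~3, let $e$ be the outer unit conormal of $\Gamma(t)$ along $\p\Gamma(t)$. By~\eqref{eq:balance}, the outgoing tangents of the simple sheets sum to $me$. The divergence theorem on these sheets gives
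\[
\int_{\p A(t)}\operatorname{div}_{\p A(t)}B\,d\H^{d-1}=-\int_{\p A(t)}H\nu\cdot B\,d\H^{d-1}-m\int_{\p\Gamma(t)}e\cdot B\,d\H^{d-2}.
\]
Take bounded fields $B$ that equal $e$ times a fixed cutoff in time on $\p\Gamma(t)$, and whose supports shrink to $\p\Gamma(t)$. For any $V\in L^2$, the right-hand side of~\eqref{eq:BV} tends to zero. The left-hand side does not.

ii) Use the symmetric flow of Proposition~\ref{prop:cone} with multiplicity $2m$. Place it in a small ball in which $\Omega$ is the half-space $\{z>0\}$. Repeat the argument with the symmetric flows from Theorem~\ref{thm:gluing} and with case (b) of Lemma~\ref{lem:AC}, and let $A(t)$ be the part of the phase in $\Omega$.

The part in $\Omega$ of the area measure of each smooth flow is half of its push-forward under $z\mapsto|z|$. This operation commutes with weak convergence. So the limit has multiplicity $m$ on the disc $\Gamma(t)\subset\p\Omega$. Property~3 follows as before, because $e=e_r$ is tangent to $\p\Omega$ and the $e_r$-components of the tangents of the upper sheets sum to $m$. \qed

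\end{document}
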